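\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{{\bf K}}
\newcommand{\Rm}{{\bf R}}
\newcommand{\g}{{\bf g}}
\newcommand{\w}{{\bf w}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cF}{{\cal F}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.}

\title{\Large On Negatively Curved Finsler Manifolds\\ with Extremal Parallel Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a rank rigidity theorem for compact negatively curved Finsler manifolds of dimension $n\geq 3$. If along every geodesic the largest flag curvature is attained by a parallel vector field, then the metric is the sum of a locally symmetric Riemannian metric and a closed $1$-form. The largest flag curvature need not be constant, and the metric need not be reversible. As an application, among Finsler metrics with $\K\leq -1$ on a compact negatively curved locally symmetric manifold, only the symmetric metric has the least topological entropy.
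\end{abstract}

\section{Introduction}

A basic question in Finsler geometry is how much of a metric is determined by its flag curvature $\K$. On compact manifolds with $\K<0$ there are three classical answers. Akbar-Zadeh \cite{AZ} proved that the metric is Riemannian if $\K$ is constant. Foulon \cite{Fo3}\cite{Fo4} proved that a reversible metric whose curvature is parallel along geodesics is Riemannian and locally symmetric. Mo and Shen \cite{MS} proved that a metric of scalar curvature is of Randers type when $n\geq 3$. Each of these theorems prescribes the behaviour of \emph{all} flags along a geodesic. Other results assume instead that a non-Riemannian quantity, such as the S-curvature, is constant \cite{Sh2}\cite{GGR}.

In Riemannian geometry one flag is enough. Hamenst\"adt \cite{Ha3} proved that a compact manifold with sectional curvature at most $-1$ is locally symmetric if every geodesic carries a parallel field of curvature $-1$. We show that the same phenomenon underlies the three Finsler theorems above.

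For a unit vector $y$, let $\kappa(y)$ be the largest flag curvature with flagpole $y$. Let $W\neq 0$ be a parallel field along a unit speed geodesic $\gamma$, orthogonal to $\dot\gamma$. We call $W$ \emph{extremal} if the flag spanned by $\dot\gamma(t)$ and $W(t)$ has curvature $\kappa(\dot\gamma(t))$ for all $t\in\R$.

\begin{thm}\label{main}
Let $(M,F)$ be a compact negatively curved Finsler manifold of dimension $n\geq 3$. Every geodesic carries an extremal parallel field if and only if
\[ F=\alpha+\beta, \]
where $\alpha$ is a locally symmetric Riemannian metric of negative curvature and $\beta$ is a closed $1$-form.
\end{thm}

Scalar curvature is the case in which every parallel field orthogonal to a geodesic is extremal. So Theorem \ref{main} contains the theorem of Mo and Shen. It reaches the same Randers conclusion from a single field, and the complex, quaternionic and Cayley hyperbolic manifolds now appear as further models. Since $\kappa$ may vary, the theorem seems to be new even for Riemannian metrics.

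The condition on the dimension is needed, because every Finsler surface satisfies the hypothesis. Compactness cannot be replaced by completeness, as the Hilbert metrics show. Our argument concerns the largest flag curvature; for the smallest one, in the Riemannian case, see \cite{CNS}.

When $\kappa$ is constant the $1$-form disappears, and we obtain Hamenst\"adt's theorem for all Finsler metrics.

\begin{cor}\label{cor1}
Let $(M,F)$ be a compact Finsler manifold of dimension $n\geq 3$ with $\K\leq -1$. The following are equivalent.
\begin{enumerate}
\item[(a)] Every geodesic carries a parallel field which spans with it a flag of curvature $-1$ at all times.
\item[(b)] The smallest positive Lyapunov exponent of the Liouville measure equals $1$.
\item[(c)] $F$ is Riemannian and locally symmetric, with maximal curvature $-1$.
\end{enumerate}
\end{cor}

If the curvature is parallel, then $\kappa$ is a continuous first integral of a transitive flow, hence constant. Thus for $n\geq 3$ the corollary contains the theorems of Akbar-Zadeh and Foulon, without reversibility.

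The hypothesis of Theorem \ref{main} can also be forced by topology and entropy. Let $h(F)$ denote the topological entropy of the geodesic flow.

\begin{thm}\label{entropy}
Let $(N,\alpha_0)$ be a compact locally symmetric manifold of dimension $n\geq 3$ with maximal sectional curvature $-1$. Let $(M,F)$ be a compact Finsler manifold with $\K\leq -1$, homotopy equivalent to $N$. Then $h(F)\geq h(\alpha_0)$. Equality holds if and only if $F$ is Riemannian and $(M,F)$ is isometric to $(N,\alpha_0)$.
\end{thm}

For Riemannian $F$ this is due to Pansu \cite{Pa} and Hamenst\"adt \cite{Ha2}. Bourdon \cite{Bo} treated CAT$(-1)$ spaces, but a non-Riemannian Finsler manifold is never CAT$(-1)$.

Several ingredients of the proof are borrowed. The study of the slowest unstable directions through rectifiable curves is Hamenst\"adt's idea \cite{Ha2}\cite{Ha3}; see also \cite{Bu}\cite{CNS}. The argument excluding invariant foliations of the ideal boundary is Foulon's \cite{Fo2}. We also use the classification of Benoist, Foulon and Labourie \cite{BFL}.

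Dynamics alone cannot determine a Finsler metric, since a small contact deformation of the fibration $SM\to M$ changes the metric without changing the flow. The new step is to use the integrability of this fibration. It determines the whole curvature operator from $\kappa$ (Lemma \ref{lembr}), and later it identifies the fibres with those of the symmetric model.

\section{Preliminaries}

In this section we fix notation and state the results that we quote. Throughout, $M$ is compact, connected and without boundary, $n\geq 3$, and $F$ is $C^\infty$ and strongly convex away from the zero section, with $\K<0$. See \cite{Sh1} for the basic notions.

Let $SM$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $X$ its generator. It is the Reeb field of the Hilbert form $\omega$. For $y\in SM$, let $Q_y$ be the orthogonal complement of $y$ with respect to the fundamental form $\g_y$. A prime denotes the covariant derivative along geodesics. Parallel translation preserves $\g$ and $Q$. The Riemann curvature $\Rm$ is a self-adjoint endomorphism of $Q$ with largest eigenvalue $\kappa$.

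We identify $H:=\ker\omega$ with $Q\oplus Q$ in the usual way, so that
\[ d\varphi_t\big(J(0),J'(0)\big)=\big(J(t),J'(t)\big)\quad\mbox{when } J''+\Rm J=0, \]
\[ d\omega\big((v_1,w_1),(v_2,w_2)\big)=\g(w_1,v_2)-\g(v_1,w_2). \]
The vertical bundle $V:=0\oplus Q$ is tangent to the fibres of $SM$, so it is integrable.

\bigskip
The flow is Anosov \cite{Fo1}. Its unstable and stable bundles $E^u$ and $E^s$ are the graphs of continuous self-adjoint operators $U^+>0$ and $U^-<0$, which solve $U'+U^2+\Rm=0$. We give $(w,U^+w)\in E^u$ the length $|w|$, and write $d^u$ for the resulting distance on strong unstable leaves.

The group $\Gamma=\pi_1(M)$ is word hyperbolic, and its boundary $\partial\Gamma$ is a sphere on which $\Gamma$ has no fixed point. Oriented geodesics of the universal cover $\tilde M$ correspond to ordered pairs of distinct points of $\partial\Gamma$. Weak stable leaves correspond to forward endpoints. The forward endpoint map is a homeomorphism from a strong unstable leaf with backward endpoint $\xi$ onto $\partial\Gamma\setminus\{\xi\}$. For these facts in the non-reversible case, see \cite{FF}.

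We call $y$ \emph{typical} if its forward orbit spends a positive lower proportion of time in every nonempty open subset of $SM$. This depends only on the weak stable leaf of $y$. The Liouville measure and the measure of maximal entropy are ergodic, have full support and have local product structure \cite{FH}. Hence on every strong unstable leaf almost every point is typical, both for the Riemannian volume and for the Margulis measure.

\begin{thm}\label{BFL}{\rm (\cite{BFL})}
Let $X$ generate a contact Anosov flow on a compact manifold of dimension at least $5$, with $C^\infty$ stable and unstable bundles. Then there is a closed $1$-form $\zeta$ with $1+\zeta(X)>0$ such that, after passing to finite covers, the flow of $X/(1+\zeta(X))$ is $C^\infty$ conjugate to the geodesic flow of a compact locally symmetric manifold of negative curvature.
\end{thm}

\begin{thm}\label{Sad}{\rm (\cite{Sa})}
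If a contact Anosov flow on a compact manifold of dimension at least $5$ acts conformally on its stable and unstable bundles, for some continuous metrics, then these bundles are $C^\infty$.
\end{thm}

The function $\kappa$ is negative and Lipschitz. Along each geodesic the equation
\[ u'+u^2+\kappa=0 \]
has one positive solution $u^+$ and one negative solution $u^-$ defined on all of $\R$. They are continuous functions on $SM$. Put
\[ \delta:=\frac{u^+-u^-}{2},\qquad f^\pm_t(y):=\exp\int_0^t u^\pm(\varphi_r y)\,dr. \]
Subtracting the two Riccati equations gives $\delta'=-(u^++u^-)\delta$. Hence
\begin{equation}\label{ff}
u^\pm=\pm\delta-\frac{\delta'}{2\delta},\qquad
f^+_tf^-_t=\frac{\delta}{\delta\circ\varphi_t},\qquad
\frac{f^+_t}{f^-_t}=\exp\Big(2\int_0^t\delta\circ\varphi_r\,dr\Big).
\end{equation}
Since $\Rm\leq\kappa$, Riccati comparison gives $U^+\geq u^+$. So every unstable Jacobi field $J\neq0$ satisfies
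\begin{equation}\label{psi}
\psi_J:=\Big(\log\frac{|J|}{f^+}\Big)'=\frac{\g\big((U^+-u^+)J,J\big)}{|J|^2}\geq 0.
\end{equation}

The difference $\Delta=u^+-\tilde u^+$ of the values of $u^+$ along two orbits satisfies $\Delta'=-(u^++\tilde u^+)\Delta-(\kappa-\tilde\kappa)$. Therefore
\[ \int_0^t|\Delta|\leq C\Big(1+\int_0^t|\kappa-\tilde\kappa|\Big). \]
This gives \emph{bounded distortion}: for $t\geq0$, the ratio $f^+_t(p)/f^+_t(q)$ is bounded above and below in each of the following two cases.
\begin{enumerate}
\item[(i)] $\varphi_tp$ and $\varphi_tq$ are at bounded distance in a strong unstable leaf.
\item[(ii)] $p$ and $q$ are at bounded distance in a weak stable leaf.
\end{enumerate}

\bigskip
Let $P_y$ be the space of all $w\in Q_y$ whose parallel translate $W$ satisfies $\Rm W=\kappa W$ for all $t$. Its nonzero elements give exactly the extremal fields. Along each geodesic, $P$ and $P^\perp$ are parallel and $\Rm$-invariant. For $w\in P_y$ the fields $f^\pm W$ are Jacobi fields. Thus
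\[ w^+:=(w,u^+w)\in E^u,\qquad w^-:=(w,u^-w)\in E^s,\qquad d\varphi_t\,w^\pm=f_t^\pm\,W(t)^\pm. \]
Let $k\geq0$ be the minimum of $\dim P_y$, and let $\cU:=\{y\in SM:\dim P_y=k\}$.

\begin{lem}\label{lemreg}
The set $\cU$ is open, dense and invariant, and $P$ is a smooth bundle on $\cU$. If $y$ is typical, then $y\in\cU$, and every unstable Jacobi field along its geodesic with $J(0)\notin P_y$ satisfies
\[ \liminf_{t\to\infty}\frac1t\log\frac{|J(t)|}{f^+_t(y)}>0. \]
\end{lem}
{\it Proof}: Define $P^T\supset P$ by requiring $\Rm W=\kappa W$ only for $|t|\leq T$. Given $z\in\cU$, choose $T$ with $P^T_z=P_z$. The dimension of $P^T$ is upper semicontinuous and $k$ is minimal. So $P^T=P$ has dimension $k$ on a compact neighbourhood $O$ of $z$. If $k\geq1$, then on $O$ it is the top eigenspace of the smooth operator obtained by averaging $\Rm$ over $[-T,T]$ with parallel translation. Hence $P$ is smooth on $O$. An open invariant nonempty set is dense and contains all typical points.

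For the last claim we may replace $J$ by its component in $P^\perp$. If $\psi_J$ vanishes on an interval, then $J'=u^+J$ there by (\ref{psi}). So on that interval $J/f^+$ is parallel and $\Rm J=\kappa J$. By compactness there is therefore an $\varepsilon>0$ with $\int_{t-T}^{t+T}\psi_J\geq\varepsilon$ whenever $\varphi_ty\in O$. These times have positive lower density.
\qed

\section{Proof of Theorem \ref{main}}

We prove a stronger statement, in which the hypothesis concerns a single geodesic.

\begin{thm}\label{main2}
Suppose that along the geodesic of some typical vector $y$ there is an unstable Jacobi field $J\neq0$ with
\[ \liminf_{t\to\infty}\frac1t\log\frac{|J(t)|}{f^+_t(y)}=0. \]
Then $F=\alpha+\beta$, where $\alpha$ is a locally symmetric Riemannian metric of negative curvature and $\beta$ is a closed $1$-form. Moreover $\alpha/F$ is a constant multiple of $\delta$ on $SM$.
\end{thm}

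By Lemma \ref{lemreg}, the hypothesis means exactly that $k\geq 1$. We assume this from now on. On $\cU$ we have the smooth invariant bundle $H_1:=P\oplus P\subset H$. Define
\[ D_0:=\R X,\qquad D_1:=D_0\oplus H_1,\qquad D_{j+1}:=D_j+[D_1,D_j]. \]
Let $\cU_0\subset\cU$ be the open, dense, invariant set on which all the $D_j$ have locally constant rank. Since there is a dense orbit, the ranks are constant on $\cU_0$. Let $s\geq1$ be the first index with $D_{s+1}=D_s$.

\begin{lem}\label{lembr}
On $\cU_0$ there are smooth, mutually orthogonal, nonzero subbundles $P_1=P,P_2,\dots,P_s$ of $Q$, parallel along geodesics, with the following properties.
\begin{enumerate}
\item[(a)] $D_j=D_0\oplus\bigoplus_{i\leq j}(P_i\oplus P_i)$.
\item[(b)] Let $E$ be any of $E^u$, $E^s$, $V$. Then $D_j\cap E$ is spanned by the brackets of length at most $j$ of sections of $H_1\cap E$, taken in the leaves of $E$.
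\item[(c)] On $P_j$ we have
\begin{equation}\label{spec}
U^\pm=\pm j\delta-\frac{\delta'}{2\delta},\qquad \Rm=\kappa-(j^2-1)\delta^2.
\end{equation}
\end{enumerate}
\end{lem}
{\it Proof}: We have $[D_i,D_j]\subset D_{i+j}$ for all $i,j\geq0$. So brackets make
\[ \n:=\bigoplus_{j\geq1}\n_j,\qquad \n_j:=D_j/D_{j-1}, \]
a bundle of graded Lie algebras generated by $\n_1=H_1$. The maps $d\varphi_t$ are isomorphisms of these algebras.

We first show that $[v^+,w^-]=0$ in $\n_2$ for all $v,w\in P$. Denote parallel translates by $v_t,w_t$. Then
\[ d\varphi_t[v^+,w^-]=f^+_tf^-_t\,[v_t^+,w_t^-], \]
and $f^+_tf^-_t$ is bounded by (\ref{ff}). If the base point is recurrent in both directions, this vector is bounded along sequences $t\to\infty$ and $t\to-\infty$. But $\n_2$ lies in $H/H_1\cong P^\perp\oplus P^\perp$, where every nonzero vector tends to infinity in one of the two directions of time. So the bracket vanishes at recurrent points, and everywhere by continuity.

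It follows that the subalgebras generated by the $w^+$ and by the $w^-$ commute, and together they span $\n$. For $\w=(w_1,\dots,w_j)\in P^j$, let $\theta^\pm(\w)\in\n_j$ be the iterated bracket of $w_1^\pm,\dots,w_j^\pm$.

The bundle $H_1\cap E^u$ is smooth along each unstable leaf, being an intersection of constant rank. Its sections along a leaf extend locally to smooth sections of $H_1$. So $\theta^+(\w)$ is represented by a bracket taken in the unstable leaf. The same holds for $\theta^-(\w)$ and the stable leaf. Induction on $j$ now gives (b) for $E^u$ and $E^s$, and
\[ D_j=D_0\oplus(D_j\cap E^u)\oplus(D_j\cap E^s). \]

Next we use the fibres. The vectors $w^+-w^-=(0,2\delta w)$ span $H_1\cap V$. Their iterated bracket in $\n_j$ is
\begin{equation}\label{vert}
\theta^+(\w)+(-1)^j\theta^-(\w).
\end{equation}
Since $V$ is integrable, this element is represented by a vertical vector. The projections of $V$ to $E^u$ and to $E^s$ are isomorphisms. By induction, the vertical brackets of length at most $j$ span a space which projects onto $D_j\cap E^u$ and onto $D_j\cap E^s$. This proves (b) for $V$. It also shows that $D_j\cap V=0\oplus Q_j$, where $Q_j$ is a smooth bundle of half the rank of $D_j\cap H$.

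The projection $\bar Q_j$ of $D_j\cap H$ to the first factor of $Q\oplus Q$ is then a smooth bundle of the same rank as $Q_j$. Let $J$ be a Jacobi field with $J(0)=0$ and $J'(0)=w\in Q_j$. By invariance, $J(t)/t$ is a smooth section of $\bar Q_j$. At $t=0$ it has value $w$ and derivative $J''(0)/2=0$. Hence $\bar Q_j=Q_j$, and $Q_j$ is parallel. Therefore $D_j\cap H=Q_j\oplus Q_j$, and $\Rm Q_j\subset Q_j$.

Let $P_j$ be the orthogonal complement of $Q_{j-1}$ in $Q_j$, with $Q_0=0$. Then (a) holds, $P_j$ is parallel and $\Rm$-invariant, and $\n_j$ is identified with $P_j\oplus P_j$ compatibly with the flow.

Finally, let $A$ and $B$ be the Jacobi fields in $P_j$ with initial data $\theta^+(\w)$ and $(-1)^{j+1}\theta^-(\w)$. Then $A$ is unstable and $B$ is stable. We have $d\varphi_t\theta^\pm(\w)=(f^\pm_t)^j\theta^\pm(\w_t)$, and (\ref{vert}) is vertical at every time. This says that $(f^+)^{-j}A=(f^-)^{-j}B$. By (\ref{ff}),
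\[ A=\exp\Big(2j\int_0^t\delta\Big)B. \]
Both fields satisfy the Jacobi equation. Differentiating twice, we obtain
\[ 4j\delta B'+(2j\delta'+4j^2\delta^2)B=0. \]
Thus $B'=(-j\delta-\delta'/2\delta)B$ and $A'=(j\delta-\delta'/2\delta)A$. The vectors $A(0)=B(0)$ span $P_j$, which gives $U^\pm$. In particular $U^+=u^++(j-1)\delta$ on $P_j$. Substituting this in $\Rm=-(U^+)'-(U^+)^2$ and using $\delta'+2\delta u^+=2\delta^2$ gives the formula for $\Rm$.
\qed

\begin{lem}\label{lemgen}
On $\cU_0$ we have $Q=P_1\oplus\cdots\oplus P_s$.
\end{lem}
{\it Proof}: We work in $S\tilde M$. Choose $y_0\in\cU_0$ on the lift of a periodic orbit. Its strong unstable leaf $\cW$ lies in $\cU_0$, because $\cU_0$ is open and invariant. By Lemma \ref{lembr}, $D_s\cap E^u$ defines a smooth foliation $\cF$ of $\cW$, whose tangent bundle is generated by $H_1\cap E^u$. Its dimension $d\geq1$ is the rank of $P_1\oplus\cdots\oplus P_s$. We must show that $d=n-1$.

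Identify $\cW$ with $\partial\Gamma\setminus\{\xi\}$, and choose $\sigma\in\Gamma$ with $\sigma\xi\neq\xi$. The leaf $\sigma\cW$ carries the foliation $\sigma\cF$. It contains a point corresponding to $\xi$, which we also call $\xi$. The identifications with the boundary give the weak stable holonomy $\chi:\sigma\cW\setminus\{\xi\}\to\cW$.

\medskip
\noindent{\it Step 1. The map $\chi$ takes each connected open subset of a leaf of $\sigma\cF$, not containing $\xi$, into a leaf of $\cF$.}

Let $c$ be a compact integral curve of a local smooth unit section of $H_1\cap E^u$ on $\sigma\cW\setminus\{\xi\}$, and put $\tilde c:=\chi\circ c$. Given close parameters $r_1,r_2$, let $T$ be the time at which $\varphi_T(c[r_1,r_2])$ has length $1$. The flow stretches $c$ by exactly $f^+_T$. By bounded distortion, $f^+_T(\tilde c(r_1))\,|r_1-r_2|$ is bounded above and below.

The orbits of $c(r)$ and $\tilde c(r)$ are forward asymptotic, up to a bounded shift of time. By the local product structure, $\varphi_T\tilde c(r_1)$ and $\varphi_T\tilde c(r_2)$ are joined by a path of bounded length in their strong unstable leaf. Flow this path backwards. By (\ref{psi}) and bounded distortion,
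\[ d^u\big(\varphi_t\tilde c(r_1),\varphi_t\tilde c(r_2)\big)\leq C f^+_t(\tilde c(r_1))\,|r_1-r_2|,\qquad 0\leq t\leq T. \]
Here $T\to\infty$ as $r_2\to r_1$. Hence $\tilde c$ is Lipschitz, and at each point of differentiability
\[ |d\varphi_t\,\dot{\tilde c}(r)|\leq Cf^+_t(\tilde c(r))\qquad\mbox{for all } t\geq0. \]
By Lemma \ref{lemreg}, $\dot{\tilde c}(r)\in H_1$ whenever $c(r)$ is typical.

By Fubini's theorem, almost every integral curve of the given section consists almost everywhere of typical points. For such a curve, $\tilde c$ lies in a leaf of $\cF$. By continuity, applied in foliation charts, the same holds for every integral curve. Step 1 now follows from the Chow--Rashevskii theorem.

\medskip
\noindent{\it Step 2. Every leaf of $\cF$ is closed in $\cW$ and accumulates at $\xi$.}

The backward flow over one period, composed with a deck transformation, is a contraction of $\cW$ which fixes $y_0$ and preserves $\cF$. Choose a power $\Psi$ of it and a small closed foliation box ${\cal A}$ around $y_0$, so that $\Psi$ maps ${\cal A}$ into its interior and distinct plaques into distinct plaques.

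The boxes ${\cal A}_i:=\Psi^{-i}{\cal A}$ increase and exhaust $\cW$. Each plaque of ${\cal A}_{i+1}$ meets ${\cal A}_i$ in at most one plaque. So a leaf meets each ${\cal A}_i$ in at most one plaque, and is therefore closed. It also meets $\partial{\cal A}_i$ for all large $i$, so it accumulates at $\xi$.

\medskip
\noindent{\it Step 3.} Take a foliation box of $\sigma\cF$ around $\xi$, and let $\Pi_0$ be the plaque through $\xi$. Let $L$ be any leaf of $\cF$. By Step 2, $L$ meets plaques $\Pi_i$ of this box which converge to $\Pi_0$. If some $\Pi_i$ equals $\Pi_0$, then $L$ contains a component of $\Pi_0\setminus\{\xi\}$, by Step 1. Otherwise $L$ contains every $\Pi_i$, by Step 1, and so it contains $\Pi_0\setminus\{\xi\}$, since it is closed.

The set $\Pi_0\setminus\{\xi\}$ has at most two components. Hence $\cF$ has at most two leaves, which forces $d=n-1$.
\qed

\bigskip
A line field generates no new directions, and $n-1\geq2$. So Lemma \ref{lemgen} implies that $k\geq2$.

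\begin{lem}\label{lemsm}
We have $\cU=SM$. The function $\delta$ and the bundles $P_j$, $E^u$, $E^s$ are smooth on $SM$, and (\ref{spec}) holds everywhere.
\end{lem}
{\it Proof}: Suppose that $s\geq2$. By the last two lemmas, the eigenvalues of $\Rm$ on $\cU_0$ are $\kappa-(j^2-1)\delta^2$, $1\leq j\leq s$, with constant multiplicities. The functions $\kappa$ and $\delta$ are continuous and $\delta>0$. So this remains true on all of $SM$, and the eigenvalues stay distinct.

Consequently the eigenvalues and the eigenbundles are smooth. The eigenbundles extend the $P_j$, and they are parallel by continuity. The difference of the two largest eigenvalues is $3\delta^2$, so $\delta$ is smooth. By continuity (\ref{spec}) holds on $SM$, and it shows that $U^\pm$ are smooth.

If $s=1$, then $k=n-1$, so $P=Q$ and $U^\pm=u^\pm$ everywhere. The flow is conformal on $E^u$ and $E^s$. By Theorem \ref{Sad}, $u^\pm$ are smooth.
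\qed

\bigskip
\noindent{\it Proof of Theorem \ref{main2}}: We apply Theorem \ref{BFL} and pass to universal covers. Since $n\geq3$, the unit tangent bundle of $\tilde M$ is simply connected. We obtain a symmetric space $\X$ of rank one, with maximal curvature $-a^2$, and a diffeomorphism $\Theta_0:S\tilde M\to S\X$ which takes oriented orbits to oriented orbits. It is equivariant under a subgroup $\Gamma_0\subset\Gamma$ of finite index, which we may take to be a cocompact lattice in the identity component $G$ of the isometry group of $\X$.

We mark objects belonging to $\X$ with a hat. The field $X/(1+\zeta(X))$ is the Reeb field of $\omega+\zeta$, and a conjugacy of contact Anosov flows preserves the contact forms. Hence $\Theta_0^*\hat\omega=\omega+\zeta$. Modulo the flow directions, $d\Theta_0$ is therefore a symplectic isomorphism from $H$ to $\hat H$ which preserves the stable and unstable bundles.

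By (\ref{spec}), $H_1\cap E^u$ consists of the unstable vectors of slowest growth as $t\to\infty$. Likewise $H_1\cap E^s$ consists of the stable vectors of slowest growth as $t\to-\infty$. The same is true in $\X$. So, modulo the flow directions, $d\Theta_0$ takes $H_1$ to $\hat H_1$. It also takes the symplectic complement $P^\perp\oplus P^\perp$ to $\hat P^\perp\oplus\hat P^\perp$.

On $H_1\cap E^u$ consider the inner product
\[ b(v^+,w^+):=d\omega(v^+,w^-)=2\delta\,\g(v,w). \]
Together with $d\omega$ and $H_1\cap E^s$, it determines the map $w^+\mapsto w^-$. Hence it determines $H_1\cap V$. By (\ref{ff}),
\begin{equation}\label{bb}
\varphi_t^*b=\exp\Big(2\int_0^t\delta\circ\varphi_r\,dr\Big)b,\qquad \hat\varphi_t^*\hat b=e^{2at}\,\hat b.
\end{equation}

Thus $\Theta_0$ carries $b$ to a flow-invariant conformal structure on $\hat H_1\cap\hat E^u$. We claim that it is the conformal class of $\hat b$. Write $S\X=G/K_0$. The bundle $\hat H_1\cap\hat E^u$ is associated with a root space $\mathfrak{g}_1$, on which the one-parameter group defining the flow acts by scalars. The structure is thus given by a continuous function from $\Gamma_0\backslash G$ to the conformal structures on $\mathfrak{g}_1$. This function is $K_0$-equivariant and invariant under the flow. By Moore's ergodicity theorem \cite{Mo} it is constant, so its value is $K_0$-invariant. Since $K_0$ acts irreducibly on $\mathfrak{g}_1$, the claim follows.

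By (\ref{bb}) there is a unique smooth function $\tau$ such that
\[ \Theta(y):=\hat\varphi_{\tau(y)}\big(\Theta_0(y)\big) \]
carries $b$ to $\hat b$. Again by (\ref{bb}),
\begin{equation}\label{speed}
d\Theta(X)=\frac{\delta}{a}\,\hat X.
\end{equation}
So $\Theta$ is a diffeomorphism. It takes $H_1\cap V$ to $\hat H_1\cap\hat V$ modulo $\hat X$.

We now show that $\Theta$ preserves the fibres. The distribution ${\cal V}:=d\Theta(V)$ is integrable. There is a linear form $\lambda$ on $\hat P$ such that
\[ d\Theta(H_1\cap V)=\{Z_v:v\in\hat P\},\qquad Z_v:=(0,v)+\lambda(v)\hat X. \]
The bundle $V$ is the sum of $0\oplus P$ and $0\oplus P^\perp$. So, modulo $\hat X$, every vector of ${\cal V}$ lies in $(0\oplus\hat P)+(\hat P^\perp\oplus\hat P^\perp)$. In particular its first component is orthogonal to $\hat P$.

For local sections $v,w$ of $\hat P$, the bracket $[(0,v),(0,w)]$ is vertical, and $[\hat X,(0,w)]=(-w,w')$. So the first component of $[Z_v,Z_w]\in{\cal V}$ is
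\[ \lambda(w)v-\lambda(v)w\in\hat P. \]
It must vanish. Since $k\geq2$, we get $\lambda=0$, that is, $d\Theta(H_1\cap V)\subset\hat V$. By Lemmas \ref{lembr}(b) and \ref{lemgen}, brackets of $H_1\cap V$ span $V$ on a dense set. As $\hat V$ is integrable, $d\Theta(V)=\hat V$.

Therefore $\Theta$ covers a diffeomorphism $\vartheta:\tilde M\to\X$. Let $\alpha$ be the pull-back of the metric of $\X$ by $\vartheta$. Projecting (\ref{speed}) to $\X$ gives $d\vartheta(y)=(\delta(y)/a)\,\Theta(y)$. Hence $\alpha=\delta/a$ on $S\tilde M$. This function is $\Gamma$-invariant, so $\alpha$ is a locally symmetric metric on $M$.

The Hilbert form of $\alpha$ is $\Theta^*\hat\omega=\omega+\zeta+d\tau$. So the difference of the Hilbert forms of $F$ and $\alpha$ is closed, and it vanishes on $V$. It is therefore the pull-back of a closed $1$-form $\beta$ on $M$. Evaluating on $X$ gives $F-\alpha=\beta$.
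\qed

\bigskip
\noindent{\it Proof of Theorem \ref{main}}: If every geodesic carries an extremal parallel field, then $k\geq1$ and Theorem \ref{main2} applies.

Conversely, let $F=\alpha+\beta$ as in the statement. Since $\beta$ is closed, $F$ and $\alpha$ are projectively equivalent. By the formulas for a projective change \cite{Sh1}, their parallel translations on $T_xM/\R y$ agree up to a scalar factor, and their Riemann curvatures on this quotient differ by a multiple of the identity. The top eigenspace is parallel for $\alpha$, hence also for $F$.
\qed

\bigskip
The two remaining statements both reduce to the next lemma. Note that $\K\leq-1$ implies $u^+\geq1$.

\begin{lem}\label{lemone}
Let $\K\leq-1$. Suppose that some unstable Jacobi field $J\neq0$ along the geodesic of a typical vector satisfies $\liminf_{t\to\infty}t^{-1}\log|J(t)|\leq1$. Then $F$ is Riemannian and locally symmetric, with maximal curvature $-1$.
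\end{lem}
{\it Proof}: By (\ref{psi}), $|J(t)|\geq|J(0)|f^+_t\geq|J(0)|e^t$. So the hypothesis of Theorem \ref{main2} holds. Moreover the continuous function $u^+-1\geq0$ has lower mean zero along a typical orbit, so it vanishes identically. Then $\kappa=-1$ and $\delta=1$. By Theorem \ref{main2}, $F$ is a constant multiple of $\alpha$.
\qed

\bigskip
\noindent{\it Proof of Corollary \ref{cor1}}: Clearly (c) implies (a). By (\ref{psi}), all positive Lyapunov exponents are at least $1$. If $W$ is as in (a), we may take it orthogonal to the geodesic, and then $e^tW$ is an unstable Jacobi field. So (a) implies (b). Since Liouville almost every vector is typical, (b) implies (c) by Lemma \ref{lemone}.
\qed

\bigskip
\noindent{\it Proof of Theorem \ref{entropy}}: Put $h:=h(F)$ and $h_0:=h(\alpha_0)$. Let $\cW$ be a strong unstable leaf in $S\tilde M$. Following \cite{Ha1}, for $p\neq q$ in $\cW$ let $t(p,q)$ be the time at which $d^u(\varphi_tp,\varphi_tq)=1$, and put $\rho(p,q):=e^{-t(p,q)}$. Since $u^+\geq1$,
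\begin{equation}\label{rho}
d^u(\varphi_tp,\varphi_tq)\leq e^t\rho(p,q)\qquad\mbox{for } t\leq t(p,q).
\end{equation}
Taking $e^{-t}=\rho(p,q)+\rho(q,z)$ in (\ref{rho}) shows that $\rho$ satisfies the triangle inequality. The flow scales the Margulis measure by $e^{ht}$, and the measures of unit $d^u$-balls are bounded above and below. Hence $(\cW,\rho)$ is Ahlfors $h$-regular.

For $\alpha_0$ the same construction gives a Carnot group $\cW_0$, with a metric bi-Lipschitz to its Carnot--Carath\'eodory metric. It is Ahlfors $h_0$-regular, and its horizontal lines contain a family of positive $h_0$-modulus \cite{Pa}.

The homotopy equivalence induces a quasi-isometry of the universal covers. For a suitable choice of $\cW_0$, its boundary map is a homeomorphism $\cW_0\to\cW$. This map is quasisymmetric. Indeed, up to a bounded error, $\log(\rho(p,z)/\rho(p,q))$ is the signed length of the part of the geodesic of $p$ between the points where the geodesics of $z$ and $q$ leave it. By the stability of quasi-geodesics, a quasi-isometry preserves such lengths up to multiplicative and additive constants.

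We use two theorems of Tyson (\cite{Ty}; see also \cite[Chapter 15]{He}). First, if an Ahlfors $h_0$-regular space, $h_0>1$, carries a curve family of positive $h_0$-modulus, then no quasisymmetric map lowers its Hausdorff dimension. This gives $h\geq h_0$. Second, a quasisymmetric homeomorphism between locally compact, connected, Ahlfors $h_0$-regular spaces changes the $h_0$-modulus by at most a constant factor.

Suppose that $h=h_0$. Then $(\cW,\rho)$ carries a curve family of positive modulus. The curves which are not locally rectifiable, or which meet a given null set in positive length, form a family of modulus zero. So there is a nonconstant curve $c$, parametrized by $\rho$-arclength, almost all of whose points are typical. By (\ref{rho}), $c$ is Lipschitz for $d^u$, and $|d\varphi_t\,\dot c(r)|\leq e^t$ for all $t$ at each point of differentiability. Since $c$ is not constant, $\dot c(r)\neq0$ at some typical point.

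By Lemma \ref{lemone}, $F$ is Riemannian and locally symmetric, with maximal curvature $-1$. By Mostow rigidity, $(M,F)$ is isometric to $(N,\alpha_0)$. The converse is clear.
\qed

\end{document}
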